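\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introprop}[introthm]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
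\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}

\title{Rouquier dimension and the $a$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Rouquier dimension of the bounded derived category of every commutative Artinian quadratic algebra in characteristic zero: it is the socle degree. In the Gorenstein case we also obtain the representation dimension, and the least number of extensions needed by a strong generator of the module category. These results come from a lower bound that holds in every Krull dimension. If a standard graded algebra $R$ in characteristic zero is defined by equations of degree at most $2r$, then its derived category has dimension at least $\dim R+\lfloor a(R)/r\rfloor$. The proof uses Goodwillie's theorem on relative $K$-theory to produce composites of ghost maps with nonzero trace.
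\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is how quickly a strong generator can build the bounded derived category, or the module category, of a commutative Noetherian ring. We prove a lower bound in terms of local cohomology and the degrees of the defining equations. For a large class of Artinian rings, which includes all Koszul ones in characteristic zero, it gives the exact answer.

Let $R$ be a Noetherian ring and $G$ an object of $D^b(\md R)$. Following \cite{BVdB}, write $\thick^{n+1}(G)$ for the objects obtained from $G$ by finite sums, summands, shifts, and at most $n$ cones. The \textit{Rouquier dimension} $\dim D^b(\md R)$ is the least $n$ for which some $\thick^{n+1}(G)$ is the whole category \cite{Rou08}. The analogous notion for $\md R$, due to Iyengar and Takahashi \cite{IT}, counts extensions of modules. Both are recalled in \S\ref{sec:generation}.

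Finiteness is well understood. For a quasi-excellent ring of finite Krull dimension, strong generators exist in $D^b(\md R)$ by Aoki \cite{Aoki}, and in $\md R$ by Dey, Lank, and Takahashi \cite{DLT}. The latter paper also bounds the Rouquier dimension from above using Loewy lengths, extending the inequality $\dim D^b(\md R)\le \ell\ell(R)-1$ for Artinian rings.

Lower bounds are harder, since they must hold for all generators at once. Work of Rouquier, Aihara--Takahashi, Letz, and Mifune \cite{Rou08,AT,Letz,Mif} has led to the inequality $\dim D^b(\md R)\ge\dim R$ for every Noetherian ring, but this does not see singularities. The principal methods that go further need extra structure. One uses central cohomology operators, as for complete intersections \cite{BIKO}. Another uses explicit families of modules, as for exterior algebras and truncated polynomial rings \cite{Rou06,Opp}. Our first result applies to every standard graded algebra in characteristic zero. Recall that the \textit{$a$-invariant} $a(R)$ is the largest degree in which $H^{\dim R}_{\fm}(R)$ is nonzero.

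\begin{introthm}\label{thm:graded}
Let $R$ be a standard graded algebra over a field of characteristic zero, and let $r\ge1$ be an integer. If $R$ is defined by equations of degree at most $2r$, then
\[
\dim D^b(\md R)\ \ge\ \dim R+\Big\lfloor \frac{a(R)}{r}\Big\rfloor .
\]
In particular, if $R$ is Cohen--Macaulay and defined by quadrics, then $\dim D^b(\md R)$ is at least the Castelnuovo--Mumford regularity of $R$.
\end{introthm}

The degrees of the equations have to appear: the ring $k[x]/(x^{2r})$ has $a$-invariant $2r-1$ and Rouquier dimension one. For Artinian rings defined by quadrics, the lower bound meets the upper bound given by the Loewy length. No grading is needed for this.

\begin{introthm}\label{thm:artinian}
Let $(R,\fm,k)$ be an Artinian local ring with $k$ of characteristic zero. Write $\operatorname{gr}_{\fm}R=k[X_1,\dots,X_n]/I$ with $n=\dim_k\fm/\fm^2$. If the quadrics in $I$ generate an ideal of height $n$, then
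\[
\dim D^b(\md R)=\ell\ell(R)-1,
\]
and the residue field is a strong generator of least generation time.
\end{introthm}

The hypothesis holds whenever $\operatorname{gr}_{\fm}R$ is quadratic, and so whenever it is Koszul. It also holds for every quotient of an Artinian complete intersection of quadrics. There is no finite generation assumption on cohomology.

Our method gives exact values for module categories as well. The second claim below is a commutative counterpart of Rouquier's computation of the representation dimension of exterior algebras \cite{Rou06}.

\begin{introcor}\label{cor:gorenstein}
Let $R$ be as in Theorem~\ref{thm:artinian}. Assume that $R$ is Gorenstein and is not a field.
\begin{enumerate}
\item The least $t$ such that $\Omega^i_R(\md R)\subseteq|G|_t$ for some $G\in\md R$ and some $i\ge0$ is $\ell\ell(R)-1$.
\item The representation dimension of $R$ is $\ell\ell(R)$.
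\end{enumerate}
\end{introcor}

This applies, for instance, to Chow rings of matroids; see Example~\ref{ex:chow}. In positive Krull dimension we do not obtain the exact value. For Cohen--Macaulay cones over smooth varieties cut out by quadrics, however, the $a$-invariant determines the Rouquier dimension up to an error of at most $\dim R+1$.

\begin{introprop}\label{prop:cones}
Let $R$ be a Cohen--Macaulay standard graded algebra of dimension $d\ge1$ over a field of characteristic zero. If $R$ is defined by quadrics, $\Proj R$ is smooth, and $a(R)\ge0$, then
\[
d+a(R)\ \le\ \dim D^b(\md R)\ \le\ 2d+a(R)+1 .
\]
\end{introprop}

All the lower bounds follow from one statement about local rings, Theorem~\ref{thm:main}. Given $G$, we find a self-extension of a perfect complex that is a long composite of ghost maps for $G$ and has nonzero trace in local cohomology. The complexes come from modules over the Clifford algebra of a system of quadratic relations, as in \cite{BGG,BEH}. We move the desired trace into the Hochschild homology of the associated noncommutative projective scheme. There Goodwillie's theorem \cite{Goo} shows that it comes from extensions of vector bundles; the link between square-zero $K$-theory and traces of endomorphisms goes back to Dundas and McCarthy \cite{DM}. Extensions of vector bundles split locally, so they become ghosts after truncation in high degree. This last step adapts an idea of Olander \cite{Ola}. The truncation itself supplies one more ghost, which makes the bound sharp. Goodwillie's theorem is the reason for our restriction to characteristic zero, and we do not know whether the results hold without it.

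\begin{notation}
The ring $R$ is always commutative and Noetherian, and $\md R$ is its category of finitely generated modules. The Loewy length $\ell\ell(R)$ of an Artinian local ring $(R,\fm)$ is the least $i$ with $\fm^i=0$. In a standard graded algebra, $\fm$ is the irrelevant ideal. Complexes are indexed cohomologically, and $P^\vee$ is the dual of a perfect complex $P$. A complex has \textit{width at most $w$} if its terms vanish outside an interval $[v,v+w]$. For a graded module $M$, we set $M(i)_d=M_{i+d}$ and $M_{\ge u}=\bigoplus_{d\ge u}M_d$. These operations are applied to complexes termwise.
\end{notation}

\section{Generation}\label{sec:generation}

We collect here what is needed about generation and about traces. Our references are \cite{BVdB,Rou08,IT} for the former and \cite{Kel,HSS,LT} for the latter.

\subsection{Thick subcategories in $D^b(\md R)$}

\begin{definition}
Let $G$ be an object of $D^b(\md R)$.
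\begin{enumerate}
\item $\thick^0(G)$ consists of the zero objects, and $\thick^1(G)$ consists of the summands of finite sums of shifts of $G$.
\item For $t\ge2$, $\thick^t(G)$ consists of the summands of extensions of an object of $\thick^1(G)$ by an object of $\thick^{t-1}(G)$.
\item The \textbf{generation time} of $G$ is the infimum of the $t$ with $\thick^{t+1}(G)=D^b(\md R)$. If it is finite, then $G$ is a \textbf{strong generator}. The infimum of all generation times is $\dim D^b(\md R)$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rmk:basic}
An extension of an object of $\thick^t(G)$ by an object of $\thick^{t'}(G)$ lies in $\thick^{t+t'}(G)$. If $\fm$ is a maximal ideal, then a bounded complex of finitely generated modules killed by $\fm^t$ lies in $\thick^t(R/\fm)$, as its $\fm$-adic filtration shows. Rouquier dimension does not increase under localization \cite[Lemma 4.2]{AT}.
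\end{remark}

\begin{lemma}\label{lem:ghost}
Let $H_0\to H_1\to\dots\to H_t$ be natural transformations between cohomological functors on $D^b(\md R)$.
\begin{enumerate}
\item If each vanishes on all shifts of $G$, then the composite vanishes on $\thick^t(G)$.
\item If $t=2$ and both vanish on all shifts of all modules, then the composite is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is the ghost lemma \cite[Lemma 4.11]{Rou08}. The second follows, because a bounded complex lies in $\thick^2(N)$, where $N$ is the sum of its modules of cycles and boundaries.
\end{proof}

\subsection{Strong generation in $\md R$}

\begin{definition}
Let $G$ be an object of $\md R$.
\begin{enumerate}
\item Set $|G|_0=0$ and $|G|_1=\add G$. For $t\ge2$, $|G|_t$ consists of the summands of extensions of a module in $|G|_1$ by a module in $|G|_{t-1}$.
\item $G$ is a \textbf{strong generator} of $\md R$ if it has $R$ as a summand and, for some $i$ and $t$, the class $\Omega^i_R(\md R)$ of $i$-th syzygies lies in $|G|_t$.
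\item If $R$ is Artinian, its \textbf{representation dimension} is the least global dimension of $\End_R(G)$, as $G$ ranges over the generator-cogenerators of $\md R$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rmk:auslander}
One has $|G|_t\subseteq\thick^t(G)$. We use three facts of Auslander \cite{Aus} about an Artinian ring $R$. If $G$ is a generator-cogenerator and $\End_R(G)$ has global dimension $g\ge2$, then every module has a resolution of length at most $g-2$ by objects of $\add G$. If $R$ is not semisimple, then its representation dimension is at least two. If $R$ is self-injective, then its representation dimension is at most its Loewy length.
\end{remark}

\subsection{Traces}

All dg categories, and all Hochschild and cyclic complexes, are taken over $\QQ$. Derived categories carry their usual enhancements.

\begin{remark}\label{rmk:hh}
For a small dg category $\sC$ and a bimodule $\cM$, we write $\HH(\sC,\cM)$ for the Hochschild complex. It is exact in $\cM$, functorial in the pair $(\sC,\cM)$, and Morita invariant. For a functor $\tau$, we write $\HH(\sC,\tau)$ when $\cM$ is the bimodule $\Hom(-,\tau-)$. A morphism $\alpha\colon X\to\tau X$ has a class $[\alpha]\in\HH_0(\sC,\tau)$, with the following properties.
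\begin{enumerate}
\item If $p\colon X\to Y$ and $g\colon Y\to\tau X$, then $[gp]=[\tau(p)g]$.
\item Classes are additive on cones. In particular, shifting $\alpha$ changes its class by a sign. Also, if $g\colon W\to X$ satisfies $\alpha g=0$, then a null-homotopy of $\alpha g$ gives a morphism $\alpha'\colon\operatorname{cone}(g)\to\tau\operatorname{cone}(g)$ with $[\alpha']=[\alpha]$.
\end{enumerate}
\end{remark}

\begin{remark}\label{rmk:trace}
Suppose $R$ contains $\QQ$. Let $\fa$ be an ideal with the same radical as $(x_1,\dots,x_e)$, and let $\check C$ be the extended \v{C}ech complex on $x_1,\dots,x_e$. Let $\operatorname{Perf}_\fa R$ be the dg category of bounded complexes of finitely generated projective modules with $\fa$-power torsion cohomology. On this category, $\check C\otimes_R\Hom(-,-)\to\Hom(-,-)$ is a quasi-isomorphism of bimodules. The supertrace $\check C\otimes_R\Hom(P,P)\to\check C$ kills graded commutators, so it induces a homomorphism
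\[
\tr\colon\HH_0(\operatorname{Perf}_\fa R,[e])\to H^e_\fa(R).
\]
In particular, a morphism $g\colon P\to P[e]$ with $\tr[g]\ne0$ is nonzero in $D^b(\md R)$.

Let $P$ be the Koszul complex on $x_1^m,\dots,x_e^m$, placed in degrees $0,\dots,e$. Let $g$ have the single component $f\colon P^0\to P^e$, where $f\in R$. Then
\begin{equation}\label{eq:koszul}
\tr[g]=\pm\Big[\frac{f}{x_1^m\cdots x_e^m}\Big].
\end{equation}
For $e=0$ this reads $\tr[g]=f$. For $e=1$, once $x_1$ is inverted, $g$ is the coboundary of the endomorphism $f/x_1^m$ of $P^0$, whose supertrace is $f/x_1^m$. The general case follows by taking tensor products.
\end{remark}

\begin{remark}\label{rmk:goodwillie}
Let $K^{\inf}$ be the fiber of the Chern character $K(-)_\QQ\to\HN(-)$ from rational nonconnective $K$-theory to negative cyclic homology. It is a localizing invariant. Goodwillie's theorem \cite{Goo}, in the form given in \cite[\S3]{LT}, states the following. If $E\to E'$ is a map of dg $\QQ$-algebras with cohomology in degrees $\le0$, and $H^0E\to H^0E'$ is surjective with nilpotent kernel, then $K^{\inf}(E)\to K^{\inf}(E')$ is an equivalence. We also use that the composite $K_0\to\HN_0\to\HH_0$ sends a perfect module to the class of its identity map.
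\end{remark}

\section{Proofs}\label{sec:proofs}

We first prove the local statement behind all of our lower bounds, and then deduce the results of the introduction.

\begin{setup}\label{setup}
Let $(R,\fm,k)$ be a Noetherian local ring containing $\QQ$. Let $0\le e<n$ be integers, and set $c=n-e$. Suppose given elements $x_1,\dots,x_n\in R$ and quadratic forms $q_1,\dots,q_c\in R[X_1,\dots,X_n]$ such that:
\begin{enumerate}
\item $q_l(x_1,\dots,x_n)=0$ for each $l$;
\item $k[X_1,\dots,X_n]/(X_1,\dots,X_e,q_1,\dots,q_c)$ is finite-dimensional over $k$.
\end{enumerate}
Set $\fa=(x_1,\dots,x_n)$. By Nakayama's lemma, $\fa$ and $(x_1,\dots,x_e)$ have the same radical. For $a\ge1$, let
\[
J_a=\Big\{\Big[\frac{f}{x_1^m\cdots x_e^m}\Big] : m\ge1,\ f\in\fa^{me+a}\Big\}\subseteq H^e_\fa(R).
\]
When $e=0$, the ideal $\fa$ is nilpotent and $J_a=\fa^a$.
\end{setup}

\begin{theorem}\label{thm:main}
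In Setup~\ref{setup}, suppose $J_a\ne0$ for some $a\ge1$, and put $s=e+a$. For every object $G$ of $D^b(\md R)$, the following hold.
\begin{enumerate}
\item Some perfect complex does not belong to $\thick^s(G)$.
\item Some finitely generated module does not belong to $\thick^{s-1}(G)$.
\end{enumerate}
In particular, $\dim D^b(\md R)\ge e+a$.
\end{theorem}

Setup~\ref{setup} and the integers $a\ge1$ and $s=e+a$ remain fixed until this theorem is proved.

\begin{definition}
Let $Z=R[\chi_1,\dots,\chi_c]$ with $\deg\chi_l=2$. Let $A$ be the Clifford algebra over $Z$ of the form $\sum_l\chi_lq_l$. Thus $A$ is generated over $Z$ by elements $y_1,\dots,y_n$ of degree one, subject to
\[
(v_1y_1+\dots+v_ny_n)^2=\sum_l q_l(v)\chi_l\qquad(v\in Z^n).
\]
It is a free $Z$-module on the ordered squarefree monomials in the $y_i$. Write $\Gr A$ for the category of graded left $A$-modules, and $\sigma$ for the twist $M\mapsto M(-a)$.
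\begin{enumerate}
\item A \textbf{lattice} is a finitely generated graded $A$-module whose graded pieces are free over $R$. It is \textbf{locally projective} if it becomes projective after inverting any one of the $\chi_l$.
\item $\sB$ is the bounded derived category of the exact category of lattices.
\item $\sD\subseteq\sB$ is the category of perfect complexes of graded $A$-modules.
\item $\sT\subseteq\sD$ consists of the objects whose cohomology is killed by a power of $(\chi)=(\chi_1,\dots,\chi_c)$. Equivalently, their cohomology vanishes in large internal degrees.
\end{enumerate}
Lattices include the graded free modules of finite rank, and are closed under extensions and kernels of surjections. Hence $\sB$ is a full subcategory of $D(\Gr A)$.
\end{definition}

The element $\theta=\sum_ix_iy_i$ satisfies $\theta^2=\sum_lq_l(x)\chi_l=0$. So multiplication by $\theta$ makes every graded $A$-module a complex of $R$-modules.

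\begin{definition}
For a bounded complex of lattices $X$, let $\Phi X$ be the complex of free $R$-modules with
\[
(\Phi X)^i=\bigoplus_{p+d=i}X^p_d
\]
and differential $d_X+(-1)^p\theta$. For a bounded complex $G$ of finitely generated $R$-modules, a morphism $\varphi$ of $\sB$ is a \textbf{$G$-ghost} if $H^*(G\otimes_R\Phi\varphi)=0$.
\end{definition}

\begin{remark}\label{rmk:phi}
The complex $G\otimes_R\Phi X$ is acyclic if $G$ or $X$ is, since both are bounded and lattices are flat over $R$. So $H^*(G\otimes_R\Phi X)$ is a functor on $D^b(\md R)\times\sB$, cohomological in each variable. The $G$-ghosts form an ideal that is stable under shifts.

If $F\in\sT$, then $F\simeq F/F_{\ge u}$ for $u\gg0$, so $\Phi F$ is perfect over $R$. Let $\iota_i$ be the $Z$-linear antiderivation of $A$ with $\iota_i(y_{i'})=\delta_{ii'}$. Then $\iota_i\theta+\theta\iota_i=x_i$ as operators on $A$, so $x_i$ is null-homotopic on $\Phi A$. It follows that $\Phi$ maps $\sT$ into $\operatorname{Perf}_\fa R$. There is a natural isomorphism of complexes $\Phi(\sigma X[s])\cong(\Phi X)[e]$. With Remark~\ref{rmk:trace}, this gives a homomorphism
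\[
\rho\colon\HH_0(\sT,\sigma[s])\to H^e_\fa(R),\qquad \rho[\psi]=\tr[\Phi\psi].
\]
\end{remark}

\begin{lemma}\label{lem:realize}
The image of $\rho$ contains $J_a$.
\end{lemma}

\begin{proof}
Let $A'\subseteq A$ be the $Z$-subalgebra generated by $y_{e+1},\dots,y_n$. It is the Clifford algebra of the form obtained by setting $X_1=\dots=X_e=0$, and $A$ is free as a right $A'$-module. The algebra in Setup~\ref{setup}(2) is an Artinian complete intersection of $c$ quadrics in $c$ variables. It is therefore Koszul, and $A'\otimes_Rk$ is its quadratic dual; see \cite[Chapter 2]{PP}. Hence $k$ has a finite free resolution over $A'\otimes_Rk$. By flatness over $R$, the minimal graded free resolution of $R=A'/A'_{\ge1}$ over $A'$ reduces modulo $\fm$ to the minimal resolution of $k$. So it is finite too.

Let $\Lambda=A/(\chi)$, the exterior algebra over $R$ on $y_1,\dots,y_n$. By the above,
\[
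N_1:=\Lambda/(y_{e+1},\dots,y_n)=A\otimes_{A'}R
\]
belongs to $\sT$.

Put $S=R[X_1,\dots,X_n]$. For a graded $\Lambda$-module $N$ that is free of finite rank over $R$, let $\Psi N$ be the complex with $S(d)\otimes_RN_d$ in degree $d$ and differential $\sum_iX_i\otimes y_i$. This is the correspondence of \cite{BGG}. It sends $R$ to $S$ and induces the isomorphism $\Ext^*_\Lambda(R,R)\cong S$. So it extends to an equivalence from the thick subcategory of $D(\Gr\Lambda)$ generated by the twists of $R$ onto the perfect complexes of graded $S$-modules. By construction,
\[
\Psi(\sigma N[s])\cong(\Psi N)(a)[e]\qquad\text{and}\qquad\Phi N\cong R\otimes_S\Psi N,
\]
where $X_i$ acts on $R$ as $x_i$.

Let $K_m$ be the Koszul complex on $X_1^m,\dots,X_e^m$, with $S$ in degree $0$ and $S(me)$ in degree $e$. Then $K_1\cong\Psi N_1$, and $K_m$ is an iterated extension of twists of $K_1$. Thus $N_m=\Psi^{-1}K_m$, viewed over $A$, belongs to $\sT$. Given $f\in\fa^{me+a}$, choose a form $\tilde f\in S$ of degree $me+a$ with $\tilde f(x)=f$. The map $\tilde f\colon S\to S(me+a)$ is a chain map $K_m\to K_m(a)[e]$, so it corresponds to a morphism $\psi\colon N_m\to\sigma N_m[s]$. By \eqref{eq:koszul}, we have $\rho[\psi]=\pm[f/x_1^m\cdots x_e^m]$.
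\end{proof}

There is no reason for the morphism just constructed to be a composite of ghosts. To find a better one, we pass to the quotient of $\sD$ by $\sT$.

\begin{remark}\label{rmk:serre}
Let $\PP=\Proj Z\cong\PP^{c-1}_R$. After inverting any $\chi_l$, the module $A\oplus A(1)$ becomes a projective generator of the category of graded modules. The opposites of its degree zero endomorphism rings glue to a coherent $\mathcal O_\PP$-algebra $\cA$. By Serre's correspondence, $\Gr A$ modulo $(\chi)$-power torsion is the category of quasi-coherent $\cA$-modules. Write $\pi$ for the quotient functor. The twist $\sigma$ descends to $\mathcal L\otimes_\cA-$ for an invertible bimodule $\mathcal L$ on which $\mathcal O_\PP$ acts centrally.

Let $\sC$ be the category of perfect complexes of $\cA$-modules. The kernel of $\pi$ on $D(\Gr A)$ is generated by the twists of the Koszul complex of $\chi_1,\dots,\chi_c$ on $A$, and these lie in $\sT$. By \cite{Nee}, $\sC$ is the idempotent completion of $\sD/\sT$. A morphism of $\sB$ is inverted by $\pi$ exactly when it is a quasi-isomorphism in large internal degrees, and for $X,Y\in\sB$ one has the usual formula
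\begin{equation}\label{eq:roof}
\Hom(\pi X,\pi Y)=\varinjlim_m\Hom_\sB(X_{\ge m},Y).
\end{equation}

A \textbf{vector bundle} is a coherent, locally projective $\cA$-module. If $M$ is finitely generated and $\pi M$ is a vector bundle, then $\pi M$ is flat over $R$, so $M_d$ is free over $R$ for $d\gg0$. Hence every vector bundle has the form $\pi M$ for a locally projective lattice $M$.
\end{remark}

\begin{lemma}\label{lem:boundary}
Put $\tau=\sigma[s-1]$. There is an isomorphism
\[
\partial\colon\HH_0(\sC,\tau)\to\HH_0(\sT,\sigma[s])
\]
with the following property. Let $X'\xrightarrow{\iota}X\xrightarrow{p}F\xrightarrow{\delta}X'[1]$ be a triangle in $\sD$ with $F\in\sT$, and let $\beta\colon X'\to\tau X$ be a morphism. Then $\partial[\pi(\beta)\pi(\iota)^{-1}]$ is, up to sign, the class of
\[
F\xrightarrow{\ \delta\ }X'[1]\xrightarrow{\ \beta[1]\ }\sigma X[s]\xrightarrow{\ \sigma(p)[s]\ }\sigma F[s].
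\]
\end{lemma}

\begin{proof}
On $D(\Gr A)$ there is a triangle of functors
\[
\Gamma\xrightarrow{\epsilon}\operatorname{id}\xrightarrow{\eta}L\xrightarrow{\kappa}\Gamma[1],
\]
where $\Gamma$ is local cohomology with support in $(\chi)$. It gives a triangle
\[
\HH(\sD,\Gamma\tau)\to\HH(\sD,\tau)\to\HH(\sD,L\tau).
\]
The inclusion of $\sT$ identifies the first term with $\HH(\sT,\tau)$, and $\pi$ identifies the last with $\HH(\sC,\tau)$. This is the localization theorem for traces \cite[\S3]{HSS}, due to Keller \cite{Kel} for trivial coefficients. Let $\partial$ be the connecting map, which is induced by $\kappa$.

The middle term can be computed on the generators $A(i)$ of $\sD$. A Hochschild chain there is a sum of strings of maps
\[
A(i_0)\to A(i_1)\to\dots\to A(i_t)\to A(i_0-a).
\]
A nonzero string would require $i_0\le i_1\le\dots\le i_t\le i_0-a$. As $a\ge1$, we get $\HH(\sD,\tau)=0$. So $\partial$ is an isomorphism.

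The morphism $\alpha=\pi(\beta)\pi(\iota)^{-1}$ corresponds to a morphism $\hat\alpha\colon X\to L\tau X$ with $\hat\alpha\iota=\eta\beta$. Complete $(\beta,\hat\alpha)$ to a morphism of triangles. This gives $g\colon F\to\Gamma\tau X[1]$ with $gp=\kappa\hat\alpha$ and $\epsilon[1]\,g=\pm\beta[1]\,\delta$. By Remark~\ref{rmk:hh}(1),
\[
\partial[\alpha]=[\kappa\hat\alpha]=[gp]=[\Gamma\tau(p)[1]\circ g].
\]
Composing with the isomorphism $\epsilon\colon\Gamma\tau F\to\tau F$ gives the stated formula.
\end{proof}

The next statement is the place where characteristic zero is essential.

\begin{proposition}\label{prop:bundles}
For $j\ge1$, the $\QQ$-vector space $\HH_0(\sC,\sigma[j])$ is spanned by the classes of morphisms $V\to\sigma V[j]$ with $V$ a vector bundle.
\end{proposition}

\begin{proof}
Let $\cM$ be the $\sC$-bimodule $\Hom(-,\sigma(-)[j-1])$, and let $\widetilde\sC=\sC\oplus\cM$ be the trivial square-zero extension of dg categories.

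\textit{Step 1. The map $K^{\inf}(\widetilde\sC)\to K^{\inf}(\sC)$ is an equivalence.}
Consider the trivial square-zero extension $\widetilde\cA=\cA\oplus\mathcal L[j-1]$, a quasi-coherent sheaf of dg algebras on $\PP$. The objects $\widetilde\cA\otimes_\cA X$ with $X\in\sC$ generate the perfect $\widetilde\cA$-modules, and the dg category they form is $\widetilde\sC$. A localizing invariant of perfect modules over a quasi-coherent sheaf of dg algebras satisfies Zariski descent; see \cite{TT} and \cite[Appendices A and B]{LT}. By Mayer--Vietoris for the standard cover of $\PP$, it is enough to treat $\widetilde\cA(U)\to\cA(U)$ for $U$ affine. Since $j\ge1$, Remark~\ref{rmk:goodwillie} applies to this map.

\textit{Step 2. The classes of morphisms $X\to\sigma X[j]$ with $X\in\sC$ span.}
The projection $\nu\colon\widetilde\sC\to\cM$ is a derivation. So it defines a morphism $\widetilde\sC\to\cM[1]$ in the derived category of $\widetilde\sC$-bimodules. Let $\lambda$ be the composite
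\[
\HH(\widetilde\sC)\to\HH(\widetilde\sC,\cM[1])\to\HH(\sC,\cM[1])=\HH(\sC,\sigma[j]).
\]
On normalized Hochschild chains, $\lambda$ is the cap product with $\nu$:
\[
\lambda\big(b_0[b_1|\cdots|b_t]\big)=\pm\,\bar b_0\,\nu(b_1)\,[\bar b_2|\cdots|\bar b_t],
\]
where a bar denotes the image in $\sC$, and the Koszul sign depends only on the degree of $b_0$.

Take a class in $\HH_0(\sC,\sigma[j])=\HH_{-1}(\sC,\cM)$. Represent it by a cycle $z$, which is a sum of chains $\mu[b_1|\cdots|b_t]$ with $\mu$ in $\cM$ and the $b_i$ in $\sC$. We may regard $z$ as a Hochschild cycle of $\widetilde\sC$. Let $B$ be Connes' operator. It sends $\mu[b_1|\cdots|b_t]$ to $1[\mu|b_1|\cdots|b_t]$ plus a signed sum of the other cyclic rotations of the bracket. In those other terms the first entry of the bracket lies in $\sC$, so $\lambda$ kills them. Therefore $\lambda(Bz)=\pm z$.

The chain $Bz$ is killed by the Hochschild differential and by $B$. Hence it defines a class in $\HN_0(\widetilde\sC)$. This class maps to zero in $\HN_0(\sC)$, because every term of $Bz$ has an entry in $\cM$. By Step 1, it is the Chern character of an element of $K_0(\widetilde\sC)_\QQ$. It follows that $[z]$ is a rational combination of classes $\lambda[\operatorname{id}_{\widetilde X}]$, with $\widetilde X$ a perfect $\widetilde\sC$-module.

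For such a module, $\nu$ induces a morphism $\widetilde X\to\widetilde X\otimes^L_{\widetilde\sC}\cM[1]$. Put $X=\widetilde X\otimes^L_{\widetilde\sC}\sC$, an object of $\sC$. The target of this morphism is $\sigma X[j]$, viewed over $\widetilde\sC$. By adjunction we get $\alpha\colon X\to\sigma X[j]$, and functoriality gives $\lambda[\operatorname{id}_{\widetilde X}]=[\alpha]$.

\textit{Step 3. Reduction to vector bundles.}
Let $\alpha\colon X\to\sigma X[j]$, where $X$ has Tor-amplitude in $[u,v]$ over $\cA$. We induct on $v-u$. If $u=v$, then $X$ is a shift of a vector bundle, and we are done. Suppose $u<v$. For $i\gg0$, Serre's theorems give a finite sum $W$ of copies of $\pi A(-i)\oplus\pi A(-i-1)$ and a morphism $g\colon W[-v]\to X$ that is surjective on the cohomology sheaf in degree $v$. Serre vanishing also gives
\[
\Hom(W[-v],\sigma X[j])=\Hom\big(W,\mathcal H^{v+j}(\sigma X)\big)=0,
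\]
where the last equality holds because $j\ge1$. Thus $\alpha g=0$. By Remark~\ref{rmk:hh}(2), we may replace $X$ by the cone of $g$, which has Tor-amplitude in $[u,v-1]$.
\end{proof}

We now describe two sources of ghosts.

\begin{lemma}\label{lem:split}
Let $0\to K'\to K\to K''\to0$ be an exact sequence of lattices with $K''$ locally projective, and let $G$ be a bounded complex in $\md R$. For $u\gg0$, the connecting morphism $K''_{\ge u}\to K'_{\ge u}[1]$ is a $G$-ghost.
\end{lemma}

\begin{proof}
Let $\widetilde Z=Z[\chi_1t^2,\dots,\chi_ct^2]\subseteq Z[t]$, a Noetherian ring. For a lattice $M$, put $W(M)=\bigoplus_{u\ge0}M_{\ge u}t^u$. This is a finitely generated $\widetilde Z$-module, since $M_{\ge u+2}=(\chi)M_{\ge u}$ for $u\gg0$. The differential of $G\otimes_R\Phi W(M)$ is $\widetilde Z$-linear, so its total cohomology
\[
H(M)=\bigoplus_{u\ge0}H^*\big(G\otimes_R\Phi(M_{\ge u})\big)t^u
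\]
is finitely generated over $\widetilde Z$. The connecting map $\Delta\colon H(K'')\to H(K')$ is $\widetilde Z$-linear and preserves the degree in $t$.

The given sequence splits after inverting any $\chi_l$. So there is an $N$ such that each map $\chi_l^N\colon K''\to K''(2N)$ lifts to an $A$-linear map $K''\to K(2N)$. Such a lift sends $K''_{\ge u}$ into $K_{\ge u+2N}$. Hence multiplication by $(\chi_lt^2)^N$ on $H(K'')$ factors through $H(K)$, and so this element kills the image of $\Delta$. That image is thus a finitely generated graded $\widetilde Z$-module killed by a power of $(\chi_1t^2,\dots,\chi_ct^2)$. It vanishes in large degrees in $t$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $X$ be a complex of lattices of width at most $w'$, and let $b,u,w$ be integers with $w\ge0$ and $b>u+w+w'$. Then the composite
\[
X/X_{\ge b}\to X_{\ge b}[1]\to X_{\ge u}[1]
\]
is a $G$-ghost for every complex $G$ in $\md R$ of width at most $w$.
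\end{lemma}

\begin{proof}
Let $z$ be a cocycle of degree $i$ in $G\otimes_R\Phi(X/X_{\ge b})$. Its components lie in modules $G^v\otimes_RX^p_d$ with $v+p+d=i$ and $d<b$. So any two internal degrees $d$ that occur in $z$ differ by at most $w+w'$. Let $\tilde z\in G\otimes_R\Phi X$ have the same components as $z$. Up to sign, the composite sends the class of $z$ to the class of the differential of $\tilde z$.

If $z$ has no component with $d=b-1$, then $\tilde z$ is a cocycle. Otherwise all components satisfy $d\ge b-1-w-w'\ge u$, so $\tilde z$ lies in $G\otimes_R\Phi(X_{\ge u})$. In both cases the differential of $\tilde z$ is a coboundary in $G\otimes_R\Phi(X_{\ge u})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Represent $G$ by a complex in $\md R$ of width at most $w$.

Suppose first that $s=1$. Then $e=0$ and $\fa$ is a nonzero nilpotent ideal, so there is a nonzero $z\in R$ with $z^2=0$. Let $P$ be the complex with $R$ in degrees $0,\dots,w+1$ and all differentials equal to $z$. Let $g_v$ be the endomorphism of $P$ that is $(-1)^vz$ in degree $v$ and zero elsewhere. Then $g_v$ is homotopic to $g_{v+1}$. The maps $G\otimes g_0$ and $G\otimes g_{w+1}$ are supported in disjoint sets of degrees, so $H^*(G\otimes g_0)=0$. On the other hand, $g_0$ has trace $z\ne0$, so $H^*(P^\vee\otimes g_0)\ne0$. By Lemma~\ref{lem:ghost}, $P^\vee\notin\thick^1(G)$. Claim (2) is trivial in this case.

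Now let $s\ge2$, and put $j=s-1$. By Lemma~\ref{lem:realize}, Lemma~\ref{lem:boundary}, and Proposition~\ref{prop:bundles}, there are a vector bundle $V$ and a morphism $\alpha\colon V\to\sigma V[j]$ such that
\[
\rho\,\partial[\alpha]\ne0 .
\]
Choose $X\in\sD$ such that $V$ is a summand of $\pi X$, and represent $X$ by a complex of finitely generated graded projective modules of width at most $w'$. The composite
\[
\alpha_X\colon\pi X\to V\xrightarrow{\alpha}\sigma V[j]\to\sigma\pi X[j]
\]
has the same class as $\alpha$, by Remark~\ref{rmk:hh}(1).

Write $V=\pi M$ for a locally projective lattice $M$. Apply \eqref{eq:roof} to the three factors of $\alpha_X$, starting with the last. This shows that $\alpha_X$ is represented by a composite
\[
\beta\colon X_{\ge m}\to K_0\to N[j]\to\sigma X[j]
\]
in $\sB$, where $K_0$ is a truncation of $M$ and $N$ is a truncation of $\sigma M$. Let $K_1,\dots,K_j$ be the successive syzygies of $K_0$ in a resolution by graded free modules of finite rank. They are locally projective lattices, and $K_0\to N[j]$ factors through the chain of connecting morphisms
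\[
K_0\to K_1[1]\to\dots\to K_j[j].
\]
For $u\ge m$, the restriction $\beta_u\colon X_{\ge u}\to\sigma X[j]$ of $\beta$ therefore factors as
\[
X_{\ge u}\to(K_0)_{\ge u}\to(K_1)_{\ge u}[1]\to\dots\to(K_j)_{\ge u}[j]\to\sigma X[j].
\]
By Lemma~\ref{lem:split}, we can fix $u$ so that $\beta_u$ is a composite of $j$ $G$-ghosts.

Next fix $b>u+w+w'$, and choose $h\ge1$ with $(\chi_1^h,\dots,\chi_c^h)X\subseteq X_{\ge b}$. Let $F\in\sT$ be the Koszul complex of $\chi_1^h,\dots,\chi_c^h$ on $X$. In the natural triangle
\[
X'\xrightarrow{\iota}X\to F\xrightarrow{\delta}X'[1]
\]
of $\sD$, the chain map $\iota$ has image $(\chi_1^h,\dots,\chi_c^h)X$, so it factors through $X_{\ge b}$. Apply Lemma~\ref{lem:boundary} to the composite of $X'\to X_{\ge u}$ with $\beta_u$. It gives $\partial[\alpha]=\pm[\psi]$, where $\psi=\varphi\gamma$ and
\[
\gamma\colon F\xrightarrow{\delta}X'[1]\to X_{\ge b}[1]\to X_{\ge u}[1],
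\qquad
\varphi\colon X_{\ge u}[1]\xrightarrow{\beta_u[1]}\sigma X[s]\to\sigma F[s].
\]
The morphism $\varphi$ is a composite of $s-1$ $G$-ghosts. The morphism $F\to X_{\ge b}[1]$ becomes zero in $X[1]$, so it factors through $X/X_{\ge b}$. By Lemma~\ref{lem:cut}, $\gamma$ is a $G$-ghost, and it is also an $E$-ghost for every module $E\in\md R$.

Let $P=\Phi F$, a perfect complex. Since $\tr[\Phi\psi]=\pm\rho\,\partial[\alpha]\ne0$, the morphism $\Phi\psi\colon P\to P[e]$ is nonzero. Under the identification $H^*(P^\vee\otimes P)=\Ext^*_R(P,P)$, the map $H^*(P^\vee\otimes\Phi\psi)$ sends the identity to $\Phi\psi$. So $\psi$ is not a $P^\vee$-ghost. As $\psi$ is a composite of $s$ $G$-ghosts, Lemma~\ref{lem:ghost}(1) shows that $P^\vee\notin\thick^s(G)$. This proves (1).

Suppose every module belonged to $\thick^{s-1}(G)$. By Lemma~\ref{lem:ghost}(1), $\varphi$ would be an $E$-ghost for every module $E$, as $\gamma$ is. By Lemma~\ref{lem:ghost}(2), $\psi$ would then be a $P^\vee$-ghost. This contradiction proves (2).
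\end{proof}

The results of the introduction now follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:graded}]
Let $k$ be the base field, $d=\dim R$, and $a=\lfloor a(R)/r\rfloor$. If $a\le0$, the claim follows from the inequality $\dim D^b(\md R)\ge d$ of \cite{Mif}. Assume $a\ge1$.

We have $H^d_\fm(R)_i\ne0$ for $0\le i\le a(R)$. For $d=0$ this holds because $R$ is generated in degree one. For $d>0$ it holds because a general linear form acts surjectively on $H^d_\fm(R)$. In particular, $H^d_\fm(R)_{ra}\ne0$.

Write $R=Q/I$ with $Q$ a polynomial ring and $I$ generated in degrees at most $2r$. The Veronese subring $Q^{(r)}$ is defined by quadrics, and its ideal $I^{(r)}$ is generated by $I_r$ and $I_{2r}$. So if $x_1,\dots,x_n$ is a basis of $R_r$, the kernel of $k[X_1,\dots,X_n]\to R^{(r)}$ is generated by quadrics. It has height $c=n-d$. Here $c\ge1$, since the top local cohomology of a polynomial ring vanishes in positive degrees. As $k$ is infinite, the kernel contains a regular sequence of quadrics $q_1,\dots,q_c$. After a general change of basis, $X_1,\dots,X_d$ is a system of parameters modulo these quadrics.

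We are thus in Setup~\ref{setup} for the ring $R_\fm$, with $e=d$. The ideal $\fa$ is primary to the maximal ideal, so $H^d_\fa(R_\fm)=H^d_\fm(R)$. Every element of $H^d_\fm(R)_{ra}$ has the form $[f/x_1^m\cdots x_d^m]$ with $f\in R_{r(md+a)}=(R_r)^{md+a}$. Hence $J_a\ne0$. Theorem~\ref{thm:main} and Remark~\ref{rmk:basic} give
\[
\dim D^b(\md R)\ge\dim D^b(\md R_\fm)\ge d+a .
\]
For the last claim, take $r=1$ and recall that a Cohen--Macaulay algebra has regularity $d+a(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:artinian}]
Put $s=\ell\ell(R)-1$. By Remark~\ref{rmk:basic}, $\thick^{s+1}(k)=D^b(\md R)$. It remains to prove that the dimension is at least $s$, and we may assume $s\ge1$.

Let $x_1,\dots,x_n\in\fm$ lift $X_1,\dots,X_n$. As $k$ is infinite, $I$ contains a regular sequence of $n$ quadrics. Lift them to quadratic forms $q_1,\dots,q_n$ over $R$. Then $q_l(x)\in\fm^3=\fm\cdot(x_1,\dots,x_n)^2$. After changing the coefficients of $q_l$ by elements of $\fm$, we may assume $q_l(x)=0$. This is Setup~\ref{setup} with $e=0$ and $\fa=\fm$. Since $J_s=\fm^s\ne0$, Theorem~\ref{thm:main} applies with $a=s$.
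\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gorenstein}]
Put $s=\ell\ell(R)-1\ge1$. By the previous proof and Theorem~\ref{thm:main}(2), an inclusion $\md R\subseteq\thick^t(G)$ forces $t\ge s$.

(1) As $R$ is self-injective, every module is an $i$-th syzygy. So $\Omega^i_R(\md R)\subseteq|G|_t$ implies $\md R\subseteq\thick^t(R\oplus G)$, and hence $t\ge s$. Conversely, the socle of $R$ is $\fm^s$. A module not killed by the socle contains a copy of $R$, which splits off. Thus every module is the sum of a free module and a module killed by $\fm^s$, and $\md R=|R\oplus k|_s$.

(2) Let $g$ be the representation dimension, attained by $G$. Remark~\ref{rmk:auslander} gives $2\le g\le s+1$ and $\md R\subseteq\thick^{g-1}(G)$. Hence $g-1\ge s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cones}]
The lower bound is Theorem~\ref{thm:graded}. Let $f\colon Y\to\operatorname{Spec}R$ be the blowup of $\fm$. It is the total space of a line bundle on $\Proj R$, so it is smooth and quasi-projective of dimension $d$. By \cite[Proposition 7.9]{Rou08}, $D^b(\coh Y)=\thick^{2d+1}(G_Y)$ for some $G_Y$. Put $b=a(R)+1$ and $\mathcal I=\fm\mathcal O_Y$. All local cohomology of $R$ vanishes in degrees $\ge b$, so
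\[
Rf_*\mathcal I^b=\bigoplus_{i\ge b}R\Gamma(\Proj R,\mathcal O(i))=\fm^b .
\]

Let $M\in D^b(\md R)$, and set $E=\mathcal I^b\otimes Lf^*M$. The projection formula gives $Rf_*E\cong\fm^b\otimes^L_RM$. Since $f$ has finite cohomological dimension and $M$ is bounded, the natural map $Rf_*E\to M$ factors through $W=Rf_*(\tau^{\ge-N}E)$ for $N\gg0$. Note that $W\in\thick^{2d+1}(Rf_*G_Y)$. Let $C$ be the cone of $W\to M$. Then $M\to C$ factors through $(R/\fm^b)\otimes^L_RM$.

Represent the last object by $P/\fm^bP$, where $P$ is a resolution of $M$ by finitely generated projective modules. Since $C$ is bounded, $M\to C$ factors further through $U=\tau^{\ge-N'}(P/\fm^bP)$ for $N'\gg0$. By Remark~\ref{rmk:basic}, $U\in\thick^b(R/\fm)$. The homotopy pullback of $M\to C\leftarrow U$ is an extension of $U$ by $W$, and the factorization exhibits $M$ as a summand of it. Therefore
\[
M\in\thick^{2d+1+b}(Rf_*G_Y\oplus R/\fm),
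\]
and $\dim D^b(\md R)\le2d+b$.
\end{proof}

\begin{example}\label{ex:chow}
Work over a field of characteristic zero.
\begin{enumerate}
\item The Chow ring of a loopless matroid of rank $t\ge2$ is defined by linear forms and quadrics, and is Gorenstein of socle degree $t-1$ \cite{AHK}. So its derived category has dimension $t-1$, and its representation dimension is $t$.
\item For $t\ge4$, the cohomology ring of $\overline{M}_{0,t}$ is quadratic \cite{Keel}, and is Gorenstein of socle degree $t-3$ when divisors are given degree one. So its derived category has dimension $t-3$, and its representation dimension is $t-2$.
\item The canonical ring of a smooth curve whose canonical embedding is cut out by quadrics is a normal domain with $d=2$ and $a(R)=1$. So its derived category has dimension at least three.
\end{enumerate}
\end{example}

\begin{remark}
The proof of Proposition~\ref{prop:cones} shows that $\dim D^b(\md R)\le\dim D^b(\coh Y)+a(R)+1$. Orlov's conjecture \cite{Orl} predicts that $\dim D^b(\coh Y)=d$. Whenever this holds for $Y$, the Rouquier dimension of $D^b(\md R)$ is $d+a(R)$ or $d+a(R)+1$. We do not know whether the first value is always the correct one.
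\end{remark}

\end{document}
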